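\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\co}{\operatorname{co}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Stability for the Riemannian Pr\'ekopa--Leindler inequality]{Sharp stability for the Pr\'ekopa--Leindler and Brunn--Minkowski inequalities on manifolds of positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a Riemannian manifold with positive (weighted) Ricci curvature, we show that bounded, compactly supported measurable functions with Pr\'ekopa--Leindler deficit $\delta$ are within $O(\sqrt\delta)$ of each other in $L^1$. The exponent is optimal on every such manifold. The same holds for sets in the Brunn--Minkowski inequality. Within an open hemisphere, the sets are moreover $O(\sqrt\delta)$-close to a common convex set.
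\end{abstract}

\maketitle

\section{Introduction}

\subsection{Brunn--Minkowski and Pr\'ekopa--Leindler inequalities on manifolds}
Let $M$ be a smooth, complete, connected Riemannian manifold of dimension $n\ge2$, without boundary. Given a smooth function $V$, put
\[
\mu=e^{-V}\vol,\qquad \Ric_V=\Ric+\Hess V .
\]
The reader may keep in mind the case of a compact manifold with $V=0$. For $t\in(0,1)$ and $A,B\subset M$, the role of the Minkowski combination $(1-t)A+tB$ is played by
\[
Z_t(A,B)=\{\gamma(t):\ \gamma:[0,1]\to M\text{ is a minimizing geodesic},\ \gamma(0)\in A,\ \gamma(1)\in B\}.
\]
The basic inequality of the subject was proved in \cite{CMS1,CMS2}.

\begin{theorem}[Cordero-Erausquin, McCann, Schmuckenschl\"ager]\label{CMS}
Assume $\Ric_V\ge0$. Let $f,g,h:M\to[0,\infty)$ be integrable functions with
\begin{equation}\label{cond}
h(z)\ge f(x)^{1-t}g(y)^t\qquad\text{whenever }z\in Z_t(\{x\},\{y\}).
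\end{equation}
Then $\int h\,d\mu\ge(\int f\,d\mu)^{1-t}(\int g\,d\mu)^t$.
\end{theorem}

For indicator functions this is the Brunn--Minkowski inequality: $\mu(C)\ge\mu(A)^{1-t}\mu(B)^t$ whenever $C\supset Z_t(A,B)$.

\subsection{Stability questions}
We ask how close $f$ and $g$ must be when the inequality is nearly an equality.

\subsubsection{The flat case}
On the line, the answer for sets goes back to Freiman. We use it in the following form (see \cite[Theorem 1.2]{BFR}).

\begin{theorem}[Freiman]\label{Freiman}
Let $A,B,C\subset\R$ be bounded and measurable, with $A+B\subset C$. If $0<\eps\le\min\{|A|,|B|\}$ and $|C|<|A|+|B|+\eps$, then $A$ lies in an interval of length less than $|A|+\eps$, and likewise for $B$.
\end{theorem}

In $\R^n$, the sharp estimate for convex sets is due to Figalli, Maggi, Pratelli \cite{FMP}. For measurable sets, Christ \cite{Ch} proved a qualitative theorem and Figalli, Jerison \cite{FJ} a quantitative one. B\"or\"oczky, Figalli, Ramos \cite{BFR} then obtained the first quantitative result for measurable functions. The optimal exponent was found by Figalli, van Hintum, Tiba, for sets in \cite{FHT1,FHT2} and for functions in \cite{FHT3}; see also Machado, Ramos \cite{MR}.

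\begin{theorem}[Figalli, van Hintum, Tiba]
Let $f,g,h$ satisfy \eqref{cond} on $\R^n$, with $\int f=\int g=1$ and $\int h\le1+\delta$. Then $f$ and a translate of $g$ are within $c(n,t)\sqrt\delta$ in $L^1$ of a common log-concave function.
\end{theorem}

\subsubsection{The curved case}
Balogh, Krist\'aly \cite{BK} described the equality cases on manifolds, and bounded the deficit from below by quantities that involve the optimal transport map. It is also standard that positive curvature makes the deficit control the Wasserstein distance between $f$ and $g$. Neither fact gives an $L^1$ bound, because measurable functions may oscillate at any scale. To our knowledge no $L^1$ rate is known for general functions or sets, even on the round sphere.

The Euclidean proofs use affine maps, cuts by parallel hyperplanes and decompositions into simplices. None of these is available on a general manifold. Our main result gives the optimal rate nonetheless.

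\begin{theorem}\label{mainPL}
Assume that $\Ric_V$ is positive definite. Let $\Omega\subset M$ be compact, $t\in(0,1)$ and $\Lambda>0$. There is $c=c(M,V,\Omega,t,\Lambda)$ with the following property. Let $f,g:M\to[0,\Lambda]$ vanish outside $\Omega$, let $h\geq 0$, and assume that these functions are measurable and satisfy \eqref{cond}. If
\[
\int f\,d\mu=\int g\,d\mu=1,\qquad\int h\,d\mu\le1+\delta\quad\text{for some }\delta\in(0,1],
\]
then
\[
\int|f-g|\,d\mu+\int|f-h|\,d\mu\le c\sqrt\delta .
\]
\end{theorem}

We derive this from a theorem on sets. It requires only the weaker curvature assumption
\begin{equation}\label{curv}
\Ric_V\ge0\qquad\text{and}\qquad\Ric_V+dV\otimes dV\ \text{ is positive definite},
\end{equation}
which, unlike positivity of $\Ric_V$, survives the passage to hypographs.

\begin{theorem}\label{mainBM}
Assume \eqref{curv}. Let $\Omega\subset M$ be compact, $t\in(0,1)$ and $v>0$. There is $c=c(M,V,\Omega,t,v)$ with the following property. Let $A,B\subset\Omega$ and $C\supset Z_t(A,B)$ be measurable, with
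\begin{equation}\label{almost}
\mu(A)=\mu(B)\ge v,\qquad\mu(C)\le(1+\delta)\mu(A)\quad\text{for some }\delta>0 .
\end{equation}
\begin{enumerate}
\item[(i)] We have $\mu(A\Delta B)\le c\sqrt\delta$.
\item[(ii)] Suppose that $M$ is a sphere, a Euclidean space or a hyperbolic space, and that $\Omega$ is convex and, in the first case, lies in an open hemisphere. Then there is a convex set $K$ with $\mu(A\Delta K)+\mu(B\Delta K)\le c\sqrt\delta$.
\end{enumerate}
\end{theorem}

\begin{remark}
The constants come from a compactness argument and are not explicit. Outside constant curvature we claim no rate for the distance to convex sets, and we claim none for the distance to log-concave functions. We do not treat the versions of Theorem~\ref{CMS} with distortion coefficients.

Some strict curvature assumption is needed, as translations in $\R^n$ show. The dependence on $\Lambda$ and $v$ is needed too: two caps of radius $r$ on the sphere with centers at distance $3r$ are disjoint, yet their deficit tends to $0$ with $r$.
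\end{remark}

The exponent $\frac12$ cannot be improved on any manifold.

\begin{example}
Suppose that $\Omega$ has an interior point $p$ and that $\Lambda$ is large. For small $\eps>0$ there are $f,g,h$ as in Theorem~\ref{mainPL} with $\delta=O(\eps^2)$ and $\int|f-g|\,d\mu\ge c\eps$.
\end{example}

\begin{proof}
Fix a small $r>0$ and a unit vector $e\in T_pM$, and put $p_s=\exp_p(s\eps e)$. For $x,y\in B(p,2r)$, let $z$ be the point of $Z_t(\{x\},\{y\})$, and consider the smooth function
\[
F(x,y,\eps)=d(z,p_t)^2-(1-t)d(x,p_0)^2-t\,d(y,p_1)^2 .
\]
Since $d(\cdot,p)^2$ is uniformly convex near $p$, we have $F(x,y,0)\le-c\,d(x,y)^2$. Moreover $\partial_\eps F(x,x,0)=0$. Hence
\[
F\le-c\,d(x,y)^2+O(\eps)\,d(x,y)+O(\eps^2)\le O(\eps^2).
\]
For $A=B(p_0,r)$ and $B=B(p_1,r)$, the set $Z_t(A,B)$ therefore lies in a ball $C$ with center $p_t$ and radius $r+O(\eps^2)$. The measure of a small ball is a smooth function of its center and radius, so $\mu(C)\le(1+O(\eps^2))\mu(A)^{1-t}\mu(B)^t$. On the other hand $\mu(A\setminus B)\ge c\eps$. Now take suitable multiples of $1_A,1_B,1_C$.
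\end{proof}

\subsection{Outline of the proofs}
The strategy comes from two ideas of \cite{BFR}. The first is that truncated hypographs of $\log f$ and $\log g$ turn the Pr\'ekopa--Leindler inequality into a Brunn--Minkowski inequality in one more dimension. The second is that the total deficit dominates an integral of one-dimensional deficits, so that Freiman's theorem makes most one-dimensional sections almost intervals. In \cite{BFR} these sections are level sets. Here they are traces of sets on geodesics. There are four stages.

\begin{enumerate}
\item We show that the optimal map from $A$ to $B$ moves points by $O(\sqrt\delta)$ on average, and contracts lengths by $O(\sqrt\delta)$ on average.

\item Freiman's theorem on short geodesics shows that, as $\delta\to0$, the sets $A,B,C$ converge in $L^1$ along a subsequence to a locally convex set.

\item Put $\sigma=\mu(A\Delta B)$ and suppose that $\sqrt\delta=o(\sigma)$. On geodesics crossing the boundary of the limit set, the gaps of $A$ and $B$ turn out to have average length $o(\sigma)$. This bound is much weaker than the linear estimate of \cite{FHT1}, but it can be absorbed. Integrating the bounds of (1) along these geodesics then gives $\sigma=o(\sigma)$. A boundary estimate for the transport map is the method of \cite{FMP}. The use of one-sided derivative bounds along rays, to get across the gaps, is taken from \cite{FHT2}.

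\item We cut the log-hypographs of $f$ and $g$ into slabs of equal measure, and apply Theorem~\ref{mainBM} in $M\times\R$ to each pair of slabs.
\end{enumerate}

These stages occupy Sections~\ref{s:transport}--\ref{s:functions}, in this order. Section~\ref{s:constant} proves Theorem~\ref{mainBM}(ii).

We write $a\lesssim b$ if $a\le cb$, with $c$ depending only on the fixed data. Along a sequence of sets, $c$ may depend on the limit but never on the index. We put $\tau=\min\{t,1-t\}$. Let $\Omega'$ be a compact set containing the $1$-neighborhood of every minimizing geodesic with endpoints in $\Omega$, and fix a rational $r_0\in(0,1)$ below the injectivity radius on $\Omega'$. The unit tangent bundle is $SM$, and $\gamma_\xi$ is the geodesic with initial velocity $\xi$. The geodesic flow $\Phi_s$ preserves the Liouville measure on $SM$.

\section{Transport estimates in the case of almost equality}\label{s:transport}

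Theorem~\ref{mainBM} is trivial for $\delta\ge1$. For $\delta<1$, replace $A,B$ by compact subsets of equal measure at least $(1-\frac\delta2)\mu(A)$. This changes the sets by $O(\delta)$, and \eqref{almost} still holds with $v/2$ and $3\delta$. Thus, in proving Theorem~\ref{mainBM}, we assume that $A,B$ are compact and that $C=Z_t(A,B)$.

We recall the following facts from \cite{Mc,CMS1,CMS2}; see also \cite[Chapters 10, 11, 14]{Vi}.

\begin{theorem}\label{OT}
Let $A,B$ be compact, with $\mu(A)=\mu(B)>0$. There are functions $\varphi,\psi$ on $M$ with
\[
\varphi(x)=\min_{y\in B}\big(\tfrac12d(x,y)^2-\psi(y)\big),\qquad\psi(y)=\min_{x\in A}\big(\tfrac12d(x,y)^2-\varphi(x)\big),
\]
such that the maps $T_s(x)=\exp_x(-s\nabla\varphi(x))$ have the following properties.
\begin{enumerate}
\item[(a)] $T=T_1$ sends $\mu|_A$ to $\mu|_B$, and $y\mapsto\exp_y(-\nabla\psi(y))$ is its inverse almost everywhere.
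\item[(b)] For a.e. $x\in A$, the function $\varphi$ has a second order Taylor expansion at $x$, and $s\mapsto T_s(x)$ is a minimizing geodesic on $[0,1]$. Along it, the matrix $Y$ of Jacobi fields with $Y(0)=I$ and $Y'(0)=-\Hess\varphi(x)$, written in a parallel frame, has positive determinant.
\item[(c)] Put $\ell_x(s)=\log\det Y(s)-V(T_sx)+V(x)$. For each $s\in[0,1]$, the image of $\mu|_A$ under $T_s$ has a density $\rho_s$ with respect to $\mu$, and $\rho_s(T_sx)=e^{-\ell_x(s)}$ for a.e. $x\in A$.
\end{enumerate}
The same holds with $(A,\varphi)$ and $(B,\psi)$ exchanged.
\end{theorem}

As minima of squared distances, $\varphi$ and $\psi$ are Lipschitz and semiconcave on $\Omega'$, with constants independent of $A,B\subset\Omega$. Let $\Theta_\varphi$ be the positive part of the largest eigenvalue of $\Hess\varphi$.

\begin{prop}\label{transport}
Under \eqref{curv} and \eqref{almost},
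\[
\int_A\big(|\nabla\varphi|+\Theta_\varphi\big)\,d\mu+\int_B\big(|\nabla\psi|+\Theta_\psi\big)\,d\mu\lesssim\sqrt\delta .
\]
\end{prop}

\begin{proof}
By symmetry we only treat $\varphi$. Fix a typical $x\in A$, and put $\gamma(s)=T_s(x)$, $d=|\gamma'|=|\nabla\varphi(x)|$ and $\ell=\ell_x$. The symmetric matrix $U=Y'Y^{-1}$ solves $U'=-U^2-\mathcal R$, where $\mathcal R$ is the curvature matrix along $\gamma$, so that $|\mathcal R|\lesssim d^2$. Therefore
\[
\ell'=\operatorname{tr}U-dV(\gamma'),\qquad-\ell''=q:=|U|^2+\Ric_V(\gamma',\gamma')\ge0 .
\]
By (a) and (c), $\ell(0)=\ell(1)=0$. Put $D(x)=\ell(t)\ge0$. Since $T_t$ maps into $C$, property (c) gives
\begin{equation}\label{intD}
\int_Ae^{D}\,d\mu\le\mu(C),\qquad\text{hence}\qquad\int_AD\,d\mu\le\delta\mu(A).
\end{equation}
We have $\ell(s)=\int_0^1\min\{s,u\}(1-\max\{s,u\})\,q(u)\,du$, and the kernel lies between $s(1-s)u(1-u)$ and $u(1-u)$. It follows that
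\[
\max\ell\le\int_0^1u(1-u)q(u)\,du\lesssim D .
\]
In particular $\int_{1/4}^{3/4}q\lesssim D$, and by concavity $|\ell'|\lesssim D$ on $[\frac14,\frac34]$. On this interval, \eqref{curv} yields
\[
d^2\lesssim\Ric_V(\gamma',\gamma')+dV(\gamma')^2\lesssim q+D^2 .
\]
Integrating, and using that $d$ is bounded, we get $d^2\lesssim D$.

Suppose $\Theta_\varphi(x)>0$, and let $e$ be a corresponding unit eigenvector. Since $U'\le-\mathcal R$, we have $\langle U(s)e,e\rangle\le-\Theta_\varphi(x)+cd^2$ for all $s$. Thus $\Theta_\varphi(x)\le|U(s)|+cd^2$. Integration over $[\frac14,\frac34]$ gives $\Theta_\varphi(x)\lesssim\sqrt D$. We conclude by \eqref{intD} and the Cauchy--Schwarz inequality.
\end{proof}

\section{The limit of almost extremal sets}\label{s:limit}

\begin{prop}\label{limit}
Assume \eqref{curv}. Let compact sets $A_j,B_j\subset\Omega$ and $C_j=Z_t(A_j,B_j)$ satisfy \eqref{almost} with $\delta_j\to0$. After passing to a subsequence, there is a nonempty open set $O$, with closure $K\subset\Omega$, such that:
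\begin{enumerate}
\item[(i)] $1_{A_j}$, $1_{B_j}$ and $1_{C_j}$ converge to $1_O$ in $L^1$;
\item[(ii)] every compact subset of $O$ lies in $C_j$ for large $j$;
\item[(iii)] if $\gamma:[0,1]\to M$ is a geodesic of length less than $r_0$, with $\gamma(0)\in K$ and $\gamma(1)\in O$, then $\gamma((0,1])\subset O$;
\item[(iv)] every neighborhood of $K$ contains $A_j\cup B_j$ for large $j$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $1_{A_j}\to a$ and $1_{C_j}\to b$ weakly$^*$ in $L^\infty$. Testing against Lipschitz functions and using Proposition~\ref{transport}, we see that also $1_{B_j}\to a$. By \eqref{almost}, $\int a\,d\mu\ge v$ and $\int b\,d\mu\le\int a\,d\mu$.

\emph{The limit is a set.} For $0<r\le r_0$ and bounded $u$ supported in $\Omega'$, put $X_ru(\xi)=\int_0^ru(\gamma_\xi(s))\,ds$. Invariance of the Liouville measure and polar coordinates give
\[
\int_{SM}|X_ru|^2=\iint u(x)u(y)k_r(x,y)\,d\vol\,d\vol,\qquad0\le k_r(x,y)\lesssim d(x,y)^{1-n}.
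\]
The kernel is integrable. Hence $X_ru_j\to0$ in $L^2(SM)$ whenever $u_j\to0$ weakly$^*$; this is a simple instance of velocity averaging \cite{GLPS}. Passing to a subsequence, for a.e. $\xi$ and every rational $r\le r_0$ we have
\begin{equation}\label{xray}
X_r1_{A_j}(\xi)\to X_ra(\xi),\qquad X_r1_{B_j}(\xi)\to X_ra(\xi),\qquad X_r1_{C_j}(\xi)\to X_rb(\xi).
\end{equation}
If $X_ra(\xi)>0$, the one-dimensional Brunn--Minkowski inequality on $\gamma_\xi([0,r])$ gives $X_rb(\xi)\ge X_ra(\xi)$. This is trivially true also when $X_ra(\xi)=0$. Dividing by $r$ and letting $r\to0$, we find $b\ge a$. Therefore $b=a$ almost everywhere.

Consequently, for a.e. $\xi$ with $X_{r_0}a(\xi)>0$, the one-dimensional deficit on $\gamma_\xi([0,r_0])$ tends to zero. By Theorem~\ref{Freiman}, the trace of $A_j$ on this arc differs from an interval by a set of length $o(1)$. By \eqref{xray}, $a\circ\gamma_\xi$ is then the indicator of an interval, up to a null set. Thus $a\in\{0,1\}$ almost everywhere. Weak$^*$ convergence of indicators to an indicator implies convergence in $L^1$. Let $O$ be the set of density points of $\{a=1\}$. Then (i) holds.

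\emph{Proof of (ii).} Let $z\in O$. For small $\rho$ and $z'\in B(z,\rho)$, consider the vectors $w\in T_{z'}M$ with $|w|\le\rho$. Those for which $\exp_{z'}(-tw)\notin A_j$ or $\exp_{z'}((1-t)w)\notin B_j$ form a set of measure
\[
\lesssim\vol(B(z,2\rho)\setminus A_j)+\vol(B(z,2\rho)\setminus B_j).
\]
If $\rho$ is small and $j$ is large, these are not all of the vectors $w$. So $B(z,\rho)\subset C_j$ for large $j$. It follows that $b=1$ a.e. on $B(z,\rho)$. Hence $O$ is open, and (ii) holds.

\emph{Proof of (iii).} For $d(x,y)<r_0$, put $P_x(y)=\exp_x(t\exp_x^{-1}y)$. Let $x\in K$ and $y\in O$. By (i) there are $x_j\in A_j$ with $x_j\to x$. Near $y$, the diffeomorphisms $P_{x_j}$ converge smoothly to $P_x$, and they map $B_j$ into $C_j$. By (i), $P_x(y)\in O$. By continuity, $P_x(y)\in K$ whenever $x,y\in K$ and $d(x,y)<r_0$.

The closed set $\gamma^{-1}(K)$ thus contains $0$ and $1$ and is stable under $(s,s')\mapsto(1-t)s+ts'$. So it equals $[0,1]$. Now $I=\gamma^{-1}(O)$ contains $1$ and satisfies $(1-t)[0,1]+tI\subset I$. Hence $I\supset[t^k,1]$ for all $k$.

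\emph{Proof of (iv).} Suppose that, along a subsequence, $x_j\in A_j$ converges to $x\notin K$. Let $y\in K$ be a point nearest to $x$, and put $E_j=B_j\cap\overline B(y,\rho)$. For small $\rho$ and large $j$, the set $Z_t(\{x_j\},E_j)$ lies in $C_j\setminus K$. By Bishop's comparison theorem its volume is $\gtrsim\vol(E_j)$, which is bounded away from zero. This contradicts (i). The argument for $B_j$ is the same.
\end{proof}

\section{The case of sets}\label{s:sets}

We now prove Theorem~\ref{mainBM}(i). If it fails, there are compact $A_j,B_j$ satisfying \eqref{almost} such that
\begin{equation}\label{contra}
\sqrt{\delta_j}=o(\sigma_j),\qquad\sigma_j:=\mu(A_j\Delta B_j)>0 .
\end{equation}
Then $\delta_j\to0$. We take $O$ and $K$ from Proposition~\ref{limit}, put $S=K\setminus O$, and drop the index $j$ from now on. Define
\[
m=1_C-(1-t)1_A-t1_B .
\]
Since $C\supset A\cap B$, we have $m\ge-1_{A\Delta B}$. Hence
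\begin{equation}\label{mass}
0\le\int m\,d\mu=o(\sigma),\qquad\int|m|\,d\mu\lesssim\sigma .
\end{equation}
By Proposition~\ref{limit}(ii) and (iv), for large $j$,
\begin{equation}\label{away}
m\ge\tau1_{A\Delta B}\quad\text{on any given compact set disjoint from }S.
\end{equation}

\noindent\textbf{$\bullet$ Step 1: geodesics crossing the boundary.}
Fix $p\in S$, and choose $q\in O$ with $R:=d(p,q)<r_0/2$. Let $\omega_0$ be the unit vector at $q$ pointing to $p$. Consider the unit vectors based on a small hypersurface through $q$ orthogonal to $\omega_0$, and let $\LL$ be a small compact neighborhood of $\omega_0$ among them. All its base points lie in $O$. The map $(\omega,s)\mapsto\Phi_s\omega$ embeds $\LL\times[0,2R]$ into $SM$. In these coordinates the Liouville measure is $d\omega\,ds$, for a smooth positive measure $d\omega$ on $\LL$. In particular,
\begin{equation}\label{fubini}
\int_\LL\int_0^{2R}u(\gamma_\omega(s))\,ds\,d\omega\lesssim\int u\,d\mu\qquad\text{for }u\ge0 .
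\end{equation}

Put $s_0(\omega)=\max\{s\le2R:\gamma_\omega(s)\in K\}$. By Proposition~\ref{limit}(iii), $\gamma_\omega([0,s_0))\subset O$. In particular $s_0(\omega_0)=R$. Since $K$ is closed and $O$ is open, $s_0$ is continuous. Shrinking $\LL$, we assume $R/2<s_0<3R/2$.

For a compact set $E\subset M$, we define its trace, its last point and its gaps along $\gamma_\omega$ by
\[
E_\omega=\{s\in[0,2R]:\gamma_\omega(s)\in E\},\qquad e_E(\omega)=\max(E_\omega\cup\{0\}),\qquad H_E(\omega)=[0,e_E(\omega)]\setminus E_\omega .
\]
The next lemma is a version of Freiman's theorem for sets that begin with a long interval.

\begin{lemma}\label{line}
Let $0<\eta<R/2$ and $J_\omega=[s_0(\omega)-\eta,s_0(\omega)+\eta]$. For large $j$ and all $\omega\in\LL$, we have $m\circ\gamma_\omega\ge0$ on $[0,2R]\setminus J_\omega$, and
\[
\int_{J_\omega}m\circ\gamma_\omega\,ds\ge0,\qquad\int_0^{2R}m\circ\gamma_\omega\,ds\ge\tau\max\{|H_A(\omega)|,|H_B(\omega)|\}.
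\]
\end{lemma}

\begin{proof}
Put $\eta'=\tau\eta/2$. By Proposition~\ref{limit}(ii), (iv) and the continuity of $s_0$, for large $j$ and all $\omega$,
\[
[0,s_0-\eta']\subset C_\omega,\qquad A_\omega\cup B_\omega\subset[0,s_0+\eta'].
\]
This gives the first claim. Let $\tilde A=A_\omega\cup[0,s_0-\eta]$ and $\tilde B=B_\omega\cup[0,s_0-\eta]$. Then $(1-t)\tilde A+t\tilde B\subset C_\omega$. Indeed, for a pair of points from $A_\omega\times B_\omega$ this holds because $\gamma_\omega$ is minimizing, and any other pair has its combination in $[0,s_0-\eta']$.

Let $\tilde b=\max\tilde B$. The set $C_\omega\cap[0,s_0+\eta]$ contains both $[0,t\tilde b]$ and $t\tilde b+(1-t)\tilde A$. So its length is at least $t\tilde b+(1-t)|\tilde A|$, and
\[
\int_{J_\omega}m\circ\gamma_\omega\,ds=|C_\omega\cap[0,s_0+\eta]|-(1-t)|\tilde A|-t|\tilde B|\ge t\,|[0,\tilde b]\setminus\tilde B| .
\]
On $[0,s_0-\eta]$ we have $m\circ\gamma_\omega\ge t(1-1_{B_\omega})$. Adding the two bounds gives the estimate for $H_B$. The one for $H_A$ is symmetric.
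\end{proof}

Let $\LL_0$ be a compact neighborhood of $\omega_0$ in the interior of $\LL$. Near $p$, choose a smooth orthonormal frame whose first vector at $p$ is $\Phi_R\omega_0$, and use it to identify all unit tangent spheres with $\mathbb S^{n-1}$. Let $\Gamma'\subset\Gamma$ be the caps around the first vector with radii $\alpha/2$ and $\alpha$. If $\alpha$ and the open neighborhood $\mathcal U$ of $p$ are small, then every $(z,\xi)\in\mathcal U\times\Gamma$ can be written uniquely as
\begin{equation}\label{coord}
(z,\xi)=\Phi_s\omega,\qquad\omega\in\LL_0,\quad R/2<s<3R/2 .
\end{equation}

\medskip
\noindent\textbf{$\bullet$ Step 2: the gaps are negligible.}

\begin{lemma}\label{weak}
If $\chi\ge0$ is a bounded Borel function which is continuous near $S$, then $\int\chi m\,d\mu=o(\sigma)$.
\end{lemma}

\begin{proof}
It suffices to show that $\int\chi m\,d\mu\ge-o(\sigma)$ for all such $\chi$. Indeed, we can then apply this bound to $\sup\chi-\chi$ and use \eqref{mass}. By a partition of unity and \eqref{away}, we may assume that $\chi$ is continuous and compactly supported in one of the sets $\mathcal U$.

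Take a continuous $\vartheta\ge0$ on $\mathbb S^{n-1}$, supported in $\Gamma$ and with integral $1$. In the coordinates \eqref{coord}, $F(\omega,s)=\chi(z)e^{-V(z)}\vartheta(\xi)$ extends by zero to a continuous function on $\LL\times[0,2R]$, and
\[
\int\chi m\,d\mu=\int_\LL\int_0^{2R}F(\omega,s)\,m(\gamma_\omega(s))\,ds\,d\omega .
\]
By Lemma~\ref{line}, the integrand is nonnegative outside $J_\omega$. The integral over $J_\omega$ becomes nonnegative if $F(\omega,s)$ is replaced by $F(\omega,s_0(\omega))$. If $\varpi$ is the modulus of continuity of $F$, then \eqref{fubini} and \eqref{mass} give $\int\chi m\,d\mu\ge-c\,\varpi(\eta)\sigma$ for large $j$. Now let $\eta\to0$.
\end{proof}

Let $\beta\ge0$ be continuous on $\LL$, equal to $1$ on $\LL_0$ and to $0$ near $\partial\LL$. The image of $\beta(\omega)\,d\omega\,ds$ under $(\omega,s)\mapsto\gamma_\omega(s)$ has a bounded density with respect to $\mu$. This density is continuous away from the endpoints $\gamma_\omega(0)$ and $\gamma_\omega(2R)$, and these form a compact set disjoint from $S$. Lemmas~\ref{line} and~\ref{weak} now give
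\begin{equation}\label{gaps}
\int_{\LL_0}\big(|H_A|+|H_B|\big)\,d\omega=o(\sigma).
\end{equation}

\medskip
\noindent\textbf{$\bullet$ Step 3: a pointwise bound for the displacement.}
Define
\[
W(\omega)=|H_A(\omega)|+|H_B(\omega)|+\int_{A_\omega}(|\nabla\varphi|+\Theta_\varphi)\circ\gamma_\omega\,ds+\int_{B_\omega}(|\nabla\psi|+\Theta_\psi)\circ\gamma_\omega\,ds .
\]
By Proposition~\ref{transport}, \eqref{contra}, \eqref{fubini} and \eqref{gaps},
\begin{equation}\label{W}
\int_{\LL_0}W\,d\omega=o(\sigma).
\end{equation}
We claim that, for a.e. $(z,\xi)\in\mathcal U\times\Gamma$ and with $\omega$ as in \eqref{coord},
\begin{equation}\label{trace}
\langle\nabla\varphi(z),\xi\rangle\le c_0W(\omega)\ \text{ if }z\in A,\qquad\langle\nabla\psi(z),\xi\rangle\le c_0W(\omega)\ \text{ if }z\in B .
\end{equation}
To see this, put $u=\varphi\circ\gamma_\omega$. This function is semiconcave, so the singular part of $u''$ is nonpositive. For a.e. $\omega$, the absolutely continuous part is at most $\Theta_\varphi\circ\gamma_\omega$ a.e. on $A_\omega$. Off $A_\omega$, both this part and $u'$ are bounded above by a constant. If $s\in A_\omega$, then $[0,s]\setminus A_\omega\subset H_A(\omega)$. So, at points of differentiability,
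\[
u'(s)\le u'(s')+cW(\omega)\quad\text{for }0<s'<R/2<s,\qquad\text{and}\qquad\int_0^{R/2}u'(s')\,ds'\le cW(\omega).
\]
Averaging over $s'$ proves the first half of \eqref{trace}. The second half is symmetric.

\medskip
\noindent\textbf{$\bullet$ Step 4: conclusion.}
For $G\subset\mathbb S^{n-1}$ and an interval $I$, consider the sectors
\[
\Sigma^\pm(z,G,I)=\{\exp_z(\pm r\xi):\xi\in G,\ r\in I\}.
\]
We record two elementary facts. First, there is $c_1>0$ such that, for every unit vector $e$,
\begin{equation}\label{cap}
|\{\xi\in\Gamma':|\langle e,\xi\rangle|\ge2c_1\}|\ge2c_1 .
\end{equation}
Second, after shrinking $\mathcal U$, there are $L_0,d_0>0$ with the following property. If $x,y\in\mathcal U$, $0<d(x,y)\le d_0$ and $\rho=L_0d(x,y)$, then $3\rho<R/2$ and
\begin{equation}\label{sector}
\Sigma^\pm(x,\Gamma',[\rho,2\rho])\subset\Sigma^\pm(y,\Gamma,[\rho/2,3\rho]).
\end{equation}
Indeed, in our frame $\exp_y^{-1}\exp_x(\pm r\xi)=\pm r\xi+O(d(x,y))+O(r^2)$. At radii in $[\rho/2,3\rho]$, the volume element in polar coordinates is comparable to $\rho^{n-1}\,dr\,d\xi$.

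Put $L=3L_0c_0/c_1$, and let $\kappa>0$ be a small constant to be fixed below. For $\omega\in\LL_0$, let $N_\omega$ be the set of $s$ such that at least one of the following holds:
\begin{itemize}
\item $s\in H_B(\omega)$;
\item $|s-e_B(\omega)|\le LW(\omega)$;
\item $|I\cap H_B(\omega)|>\kappa|I|$ for some interval $I$ containing $s$.
\end{itemize}
By the weak type $(1,1)$ maximal inequality, $|N_\omega|\le(1+2L+2/\kappa)W(\omega)$. Call $\xi\in\Gamma$ \emph{bad at} $z\in\mathcal U$ if $s\in N_\omega$ in \eqref{coord}, and \emph{good} otherwise. Let $\mathcal E$ be the set of $z\in\mathcal U$ at which the bad directions have measure at least $\kappa$. By Chebyshev's inequality and \eqref{W},
\begin{equation}\label{exc}
\mu(\mathcal E)=o(\sigma).
\end{equation}

\begin{lemma}\label{key}
If $\kappa$ and $d_0$ are small, the following holds for a.e. $x\in(A\setminus B)\cap\mathcal U$. If $y=T(x)$ lies in $\mathcal U$ and $d(x,y)\le d_0$, then $x\in\mathcal E$ or $y\in\mathcal E$.
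\end{lemma}

\begin{proof}
Suppose that $x,y\notin\mathcal E$. Put $d=d(x,y)>0$ and $\rho=L_0d$. Since $x\notin B$ and $y\in B$, the definition of $N_\omega$ gives the following, in the coordinates \eqref{coord}.
\begin{enumerate}
\item[(x)] If $\xi$ is good at $x$, then $e_B(\omega)<s-LW(\omega)$.
\item[(y)] If $\xi$ is good at $y$, then $e_B(\omega)>s+LW(\omega)$. Moreover $|I\setminus B_\omega|\le\kappa|I|$ for every interval $I$ with $s\in I\subset[0,e_B(\omega)]$.
\end{enumerate}
Integrating in polar coordinates, and treating good and bad directions separately, we obtain
\begin{equation}\label{small}
\vol\big(\Sigma^+(x,\Gamma,[\rho/2,3\rho])\cap B\big)\lesssim\kappa\rho^n,\qquad
\vol\big(\Sigma^-(y,\Gamma,[\rho/2,3\rho])\setminus B\big)\lesssim\kappa\rho^n .
\end{equation}
The implicit constants in this proof do not depend on $\kappa$.

Let $e$ and $e'$ be the initial and final unit tangents of the geodesic from $x$ to $y$. Then $\nabla\varphi(x)=-d\,e$ and $\nabla\psi(y)=d\,e'$. In our frame, $|e-e'|\le c_1$ if $d_0$ is small. By \eqref{cap}, one of two cases occurs. We take $\kappa\le\min\{c_1/2,1/4\}$.

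\emph{Case 1: $\langle e,\xi\rangle\le-2c_1$ on a subset of $\Gamma'$ of measure at least $c_1$.} Remove from this subset the directions that are bad at $x$. A set $G$ of measure at least $c_1/2$ remains. For a.e. $\xi\in G$, \eqref{trace} at $x$ gives $c_0W(\omega)\ge c_1d$, that is, $LW(\omega)\ge3\rho$. By (x), $B$ misses almost all of $\Sigma^-(x,G,[\rho,2\rho])$, which has volume $\gtrsim\rho^n$. For small $\kappa$, this contradicts \eqref{sector} and the second bound in \eqref{small}.

\emph{Case 2: $\langle e,\xi\rangle\ge2c_1$ on a subset of $\Gamma'$ of measure at least $c_1$.} Remove the directions that are bad at $y$, and call the remainder $G$. Now \eqref{trace} at $y$ gives $LW(\omega)\ge3\rho$ for a.e. $\xi\in G$. Apply (y) with $I=[s,s+2\rho]$. It shows that $B_\omega$ fills at least half of $[s+\rho,s+2\rho]$. Hence $B\cap\Sigma^+(y,G,[\rho,2\rho])$ has volume $\gtrsim\rho^n$. For small $\kappa$, this contradicts the first bound in \eqref{small}, by \eqref{sector} with $x$ and $y$ exchanged.
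\end{proof}

Let $\mathcal U'$ be an open neighborhood of $p$ with closure in $\mathcal U$. Decrease $d_0$ so that the closed $d_0$-neighborhood of $\mathcal U'$ lies in $\mathcal U$. By Proposition~\ref{transport}, the points of $A$ that $T$ moves by more than $d_0$ have measure $\lesssim\sqrt\delta=o(\sigma)$. Since $T$ preserves measure, Lemma~\ref{key} and \eqref{exc} give
\[
\mu((A\setminus B)\cap\mathcal U')\le2\mu(\mathcal E)+o(\sigma)=o(\sigma).
\]
The same holds for $B\setminus A$, by symmetry. Cover the compact set $S$, which may be empty, by finitely many such sets $\mathcal U'$. Let $X$ be the part of $\Omega'$ left uncovered. By \eqref{away} and Lemma~\ref{weak} with $\chi=1_X$, we have $\mu((A\Delta B)\cap X)=o(\sigma)$. Altogether $\sigma=o(\sigma)$. This contradiction proves Theorem~\ref{mainBM}(i).\qed

\section{The case of functions}\label{s:functions}

\begin{proof}[Proof of Theorem~\ref{mainPL}]
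On the product $\hat M=M\times\R$, put $\hat V(x,u)=V(x)-u$, so that $d\hat\mu=e^u\,d\mu\,du$. For a tangent vector $(\xi,a)$, the weighted Ricci curvature equals $\Ric_V(\xi,\xi)$. It vanishes only if $\xi=0$, and then $d\hat V(0,a)=-a$. Thus $(\hat M,\hat V)$ satisfies \eqref{curv}. A minimizing geodesic of $\hat M$ consists of a minimizing geodesic of $M$ and an affine function $u$.

Put $a_0=b_0=\Lambda$. For $k\ge1$, define levels $a_k,b_k\in(0,\Lambda)$ by
\[
\int\min\{f,a_k\}\,d\mu=\int\min\{g,b_k\}\,d\mu=2^{-k}.
\]
For $0<s\le\Lambda$ we have $sf/\Lambda\le\min\{f,s\}\le s1_\Omega$, and similarly for $g$. Hence
\begin{equation}\label{levels}
2^{-k}/\mu(\Omega)\le a_k,b_k\le2^{-k}\Lambda\qquad(k\ge0).
\end{equation}
With $r_k=a_k^{1-t}b_k^t$, consider the slabs
\begin{align*}
\mathcal A_k&=\{(x,u):a_{k+1}<e^u\le\min\{f(x),a_k\}\},\\
\mathcal B_k&=\{(x,u):b_{k+1}<e^u\le\min\{g(x),b_k\}\},\\
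\mathcal C_k&=\{(x,u):r_{k+1}<e^u\le\min\{h(x),r_k\}\}.
\end{align*}
Then $\hat\mu(\mathcal A_k)=\hat\mu(\mathcal B_k)=2^{-k-1}$, and \eqref{cond} gives $Z_t(\mathcal A_k,\mathcal B_k)\subset\mathcal C_k$. By Theorem~\ref{CMS} on $\hat M$, each $\mathcal C_k$ has measure at least $2^{-k-1}$. These sets are disjoint, and their total measure is at most $1+\delta$. Therefore
\[
\hat\mu(\mathcal C_k)\le2^{-k-1}+\delta=(1+2^{k+1}\delta)\,\hat\mu(\mathcal A_k).
\]

Translation of $u$ by $k\log2$ is an isometry of $\hat M$ that multiplies $\hat\mu$ by $2^k$. By \eqref{levels}, it maps $\mathcal A_k$ and $\mathcal B_k$ to sets of measure $\frac12$ inside $\Omega\times[-\log(2\mu(\Omega)),\log\Lambda]$. This compact set does not depend on $k$. So Theorem~\ref{mainBM}(i) applies with one constant for all $k$, and gives
\[
\hat\mu(\mathcal A_k\Delta\mathcal B_k)\lesssim2^{-k}\sqrt{2^{k+1}\delta}.
\]
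The unions of the $\mathcal A_k$ and of the $\mathcal B_k$ are the hypographs of $\log f$ and $\log g$. Hence
\[
\int|f-g|\,d\mu\le\sum_{k\ge0}\hat\mu(\mathcal A_k\Delta\mathcal B_k)\lesssim\sqrt\delta .
\]
Finally, \eqref{cond} with $x=y$ gives $h\ge\min\{f,g\}$, so that $\int|f-h|\,d\mu\le\delta+\int|f-g|\,d\mu$.
\end{proof}

\section{The case of constant curvature}\label{s:constant}

Let $M$ and $\Omega$ be as in Theorem~\ref{mainBM}(ii). We use a chart in which geodesics are straight: central projection for the sphere, and the Klein model for hyperbolic space. On $\Omega$, the measure $\mu$ is comparable to the Lebesgue measure $|\cdot|$ of the chart. The point of $Z_t(\{x\},\{y\})$ is
\[
P_x(y)=x+\theta(x,y)(y-x).
\]
Here $\theta$ is smooth near $\Omega\times\Omega$, with values in a compact subinterval of $(0,1)$. The Jacobian determinant of $P_x$ lies between two positive constants.

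The next statement is a curved analogue of a theorem of van Hintum, Spink, Tiba \cite{HST}. The subdivision scheme in its proof follows \cite{FHT1}.

\begin{prop}\label{hull}
Let $E\subset\Omega$ be compact, and let $C\supset Z_t(E,E)$ be measurable. If $C$ contains a ball of radius $r$ centered at a point $o\in E$, then $|\co(E)\setminus E|\le c(r)\,|C\setminus E|$.
\end{prop}

Call an $n$-simplex $\Sigma\subset\Omega$ \emph{$\rho$-admissible} if its vertices lie in $E$ and $\Sigma\cap C$ contains a translate of $\rho\Sigma$.

\begin{lemma}\label{simplex}
For $\rho,\eta>0$ there is $c>0$, independent of $E$ and $C$, such that every $\rho$-admissible simplex satisfies $|\Sigma\setminus E|\le\eta|\Sigma|$ or $|(\Sigma\cap C)\setminus E|\ge c|\Sigma|$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $c\to0$, and pull them back to a fixed simplex $\Delta$ by affine maps. We obtain $E_j,C_j\subset\Delta$ with $|C_j\setminus E_j|\to0$ and $|\Delta\setminus E_j|>\eta|\Delta|$. The affine maps have bounded linear parts, so a subsequence of the pulled back functions $\theta$ converges in $C^1$. Affine conjugation does not change Jacobian determinants. Hence the limit maps, still denoted by $P_x$, are local diffeomorphisms.

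Let $O$ be the set of interior points of $\Delta$ that have a neighborhood $N$ with $|N\setminus E_j|\to0$. By admissibility, $O\ne\emptyset$ after passing to a subsequence. If $x$ is a vertex of $\Delta$ or a point of $\overline O$, then $x$ is a limit of points of $E_j$. As in Proposition~\ref{limit}(iii), it follows that $P_x(O)\subset O$.

Thus $\overline O$ is convex. Iterating $P_x$ shows that it contains each vertex $x$, so $\overline O=\Delta$. Now take $y\in O$ and $x\in\Delta$. As $x'$ runs over the segment $[x,y]$, the points $P_{x'}(y)\in O$ cover $[P_x(y),y]$. By iteration, $(x,y]\subset O$. So $O$ is the whole interior of $\Delta$, and $|\Delta\setminus E_j|\to0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{hull}]
We first choose a small $\rho$, and then a small $\eta<2^{-n}$, such that a simplex $\Sigma$ with vertices in $E$ is $\rho$-admissible in each of two cases: when $o$ is one of its vertices, and when $|\Sigma\setminus E|\le(2n+2)\eta|\Sigma|$.

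The first case only requires $\rho\lesssim r$. For the second, place the origin at the barycenter of $\Sigma$, and let $z\in\rho\Sigma$ and $y\in z+\rho\Sigma$. The point $x$ with $P_x(y)=z$ satisfies $x-z=-\lambda(y-z)$, with $0<\lambda\lesssim1$. Since $-\Sigma\subset n\Sigma$, both $x$ and $y$ lie in $\Sigma$ for small $\rho$. The map $y\mapsto x$ is injective, with Jacobian bounded away from zero. So the points $y$ for which $x\notin E$ or $y\notin E$ have measure $\lesssim\eta|\Sigma|$. For small $\eta$ this is less than $\rho^n|\Sigma|$, and therefore $z\in C$.

Let $Q$ be an $n$-dimensional polytope spanned by $o$ and finitely many other points of $E$. Divide it into simplices that have vertices in $E$ and share the vertex $o$. We then repeat the following operation on each simplex $\Sigma$. If $|\Sigma\setminus E|>\eta|\Sigma|$, we stop. Otherwise, since $\eta<2^{-n}$, the set $E\cap\Sigma$ contains a point whose barycentric coordinates are all at least $1/(2n+2)$. We split $\Sigma$ into $n+1$ simplices, each obtained by replacing one vertex with this point.

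Every simplex produced in this way is $\rho$-admissible. By Lemma~\ref{simplex}, the stopped simplices have total volume $\lesssim|C\setminus E|$.

It remains to consider the points that are never stopped. At each splitting, a uniformly random point falls into any given part with conditional probability at least $1/(2n+2)$. If $n$ consecutive splittings replace $n$ different vertices, the diameter is multiplied by at most $1-1/(2n+2)$. Almost surely on the set of points never stopped, this happens infinitely often. Such a point is a limit of vertices, so it belongs to the closed set $E$. We conclude that $|Q\setminus E|\lesssim|C\setminus E|$, and we let $Q$ exhaust $\co(E)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainBM}(ii)]
By Proposition~\ref{limit}(i) and (ii), there are $\delta_0,r>0$ such that, whenever $\delta\le\delta_0$, the set $C$ contains a ball of radius $r$ centered at a point of $E=A\cap B$. For $\delta>\delta_0$ the claim is trivial. We have $Z_t(E,E)\subset C$, and part (i) gives
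\[
\mu(C\setminus E)\le\delta\mu(A)+\tfrac12\mu(A\Delta B)\lesssim\sqrt\delta .
\]
By Proposition~\ref{hull}, the convex set $K=\co(E)$ satisfies $\mu(K\setminus E)\lesssim\sqrt\delta$. Hence
\[
\mu(A\Delta K)+\mu(B\Delta K)\le2\mu(K\setminus E)+\mu(A\Delta B)\lesssim\sqrt\delta .\qedhere
\]
\end{proof}

\end{document}
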